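\documentclass{article}
\usepackage{amsmath, amssymb}

\title{The $u$-invariant of a subfield of finite index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\C{\text{\bf C}}
\def\R{\text{\bf R}}
\def\Q{\text{\bf Q}}
\def\P{\text{\bf P}}
\def\F{\text{\bf F}}
\def\Laz{\text{\bf L}}
\def\arrow{\rightarrow}
\def\qed{\ QED \vspace{.1in}}
\def\Tr{\text{Tr}}
\def\Hom{\text{Hom}}
\def\Gal{\text{Gal}}
\def\ov{\overline}

\begin{document}
\maketitle

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

The $u$-invariant of a nonreal field is the largest dimension of an
anisotropic quadratic form over it. Like cohomological dimension, it
measures the complexity of the field, but its behavior in finite
extensions is much less well understood. For a quadratic extension $K$
of a nonreal field $F$, Elman and Lam showed in 1976 that
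$u(K)\leq \frac{3}{2}u(F)$, and that in the other direction
$$u(F)\leq 4\,u(K)$$
\cite{EL}, \cite[section 37]{EKM}. The second inequality also holds
when $F$ is real and $K=F(\sqrt{-1})$. This leaves the problem of how
far the $u$-invariant can really fall, in a quadratic extension or in
an extension of degree $n$.

The natural source of examples is Merkurjev's method, in which a form
is kept anisotropic by the Schur index of its Clifford algebra
\cite{Merkurjev}. An extension of degree $n$ divides the index by at
most $n$, and so this method sees a fall of at most $2\log_2 n$. For
quadratic extensions it gives the pair $u(F)=6$, $u(K)=4$, and then
$2$-power multiples of that pair by passing to Laurent series. We know
of no earlier example in which $u(F)/u(K)$ exceeds $3/2$ for a
quadratic extension, or grows faster than $\log n$ in general.

We show that the fall can be linear in the degree. For every power of
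two $n$ and every multiple $m\geq 8$ of 4, there is an extension $K/F$
of degree $n$ with
$$u(K)=m \quad\text{and}\quad u(F)=n(m-4)+4$$
(Corollary \ref{linear}). Since the Elman-Lam inequality gives
$u(F)\leq n^2u(K)$ for a tower of quadratic extensions, the largest
possible fall in such towers grows polynomially with $n$. For quadratic
extensions we can do slightly better: for every $r\geq 2$ there is an
example with
$$u(K)=2^r \quad\text{and}\quad u(F)=2^{r+1}-2$$
(Corollary \ref{quadratic}). Here $F$ can be taken to contain $\C$, or
to be real with $K=F(\sqrt{-1})$. The anisotropic form of dimension
$2^{r+1}-2$ is a trace form from $K$, and for trace forms that
dimension is the largest possible (Lemma \ref{trace}). We do not
determine the best constant in the Elman-Lam inequality itself. Our
results place it between 2 and 4, and between 2 and 3 for fields
containing $\sqrt{-1}$.

The fields are built as Merkurjev's were, by an infinite tower of
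function fields. To bound $u(K)$ one must use the function fields of
Weil restrictions from $K$ to $F$ of quadrics, and the difficulty is to
find an invariant which survives them. The invariants behind the odd
values of the $u$-invariant found by Izhboldin, Vishik, and Karpenko
come from Chow groups \cite{Izhboldin, Vishiku, Karpenko}. Ours comes
from algebraic cobordism, specialized to a formal group law of higher
height. The function field of a large quadric does not change the group
of rational cobordism classes on a given quadric, modulo a certain
ideal $J$ of coefficients. The main point (Theorem \ref{weil}) is that,
because of Galois symmetry, a Weil restriction does not change that
group modulo a much smaller ideal. When $2=0$ in the coefficient ring
and $n$ is a power of two, the smaller ideal is $J^n$.

Two earlier ideas enter the proof. The method of comparing rational
classes over a field and over the function field of a quadric, by
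pushing forward from plane sections of small dimension, is Vishik's
\cite{Vishikgeneric}. The closest earlier result is due to Lavrenov and
Sechin, who showed that function fields of large quadrics do not change
the rational classes in Morava K-theory modulo 2 \cite{LS}. That
corresponds to the case of Theorem \ref{weil} in which there is no Weil
restriction and $J$ is the maximal ideal.

\section{Notation}

All base fields have characteristic zero, and quadratic forms are
nondegenerate unless they are members of a linear system. For a real
field $F$ we use Elman and Lam's definition: $u(F)$ is the supremum of
the dimensions of the anisotropic forms which have signature zero at
every ordering of $F$. For a finite extension $K/F$, a {\it trace form
from }$K$ means a form $\Tr_{K/F}\circ\psi$ over $F$, where $\psi$ is a
quadratic form over $K$. Its dimension is $[K:F]\dim\psi$. We write
$\ov{X}$ for the base change of a variety $X$ to the algebraic closure.

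Fix a commutative local ring $\Lambda$ of residue characteristic 2, and
a one-dimensional commutative formal group law over $\Lambda$. Write
its multiplication by 2 as
$$[2](x)=x\,a(x),\qquad a(x)=a_0+a_1x+a_2x^2+\cdots,\qquad a_0=2.$$
For a proper ideal $J\subset\Lambda$, define $s(J)$ to be the least
integer $s$ such that $x^s=0$ in the ring
$$(\Lambda/J)[[x]]/(a(x)),$$
or $\infty$ if there is no such integer. This ring is not zero, and so
$s(J)\geq 1$. If $I\subset J$, then $s(I)\geq s(J)$. For a positive
integer $n$, put
$$J_n=\sum_{t\geq 1}\frac{n}{\gcd(n,t)}\,J^t.$$
Thus $J_n\subset J_1=J$.

Let $\Omega^*$ be Levine and Morel's algebraic cobordism \cite{LM}.
The cobordism ring of any field is the Lazard ring $\Laz$, which lies
in degrees $\leq 0$, and $\Omega^i(X)=0$ for $i>\dim X$. Our formal
group law gives a homomorphism $\Laz\arrow\Lambda$, and for a smooth
quasi-projective variety $X$ we set
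$$E(X)=\Omega^*(X)\otimes_{\Laz}\Lambda.$$
We say that the elements coming from $\Omega^i(X)$ have codimension
$i$. The theory $E$ has pullbacks, projective pushforwards, and Chern
classes, all compatible with extension of the base field. It satisfies
homotopy invariance and the projective bundle formula. For $X$
projective, $\int_X:E(X)\arrow\Lambda$ denotes the pushforward to a
point. A smooth quadric hypersurface in projective space has class
$[2](h)$, where $h$ always denotes $c_1(O(1))$. We use two further
standard facts.

(A) For a dominant morphism $Z\arrow X$ of smooth varieties, the
restriction from $E(Z)$ to $E$ of the generic fiber is surjective. This
follows by spreading out and the localization sequence
\cite[Theorem 3.2.7]{LM}. Likewise, a class defined over a directed
union of fields is defined over one of them.

(B) For a smooth projective cellular variety $X$, any homogeneous
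cobordism classes which lift a basis of the Chow groups form a
$\Lambda$-basis of $E(X)$. In particular $E(X)$ does not change under
field extensions, and $E(X\times X')=E(X)\otimes_\Lambda E(X')$ for two
such varieties \cite{NZ}, \cite[section 2]{VY}.

For a smooth projective quadric $Y$ over $F$ and an extension $F'$ of
$F$, let $R_{F'}(Y)\subset E(\ov{Y})$ be the image of $E(Y_{F'})$. This
is the subring of {\it $F'$-rational classes}. Here we choose an
algebraic closure of $F'$ containing that of $F$, and use (B).

\section{Cobordism classes on a quadric}

Let $Q$ be a smooth quadric of dimension $D>0$ over an algebraically
closed field, and let $d=\lfloor D/2\rfloor$. Choose a flag of linear
subspaces $\P^0\subset\cdots\subset\P^d$ in $Q$, with classes
$l_0,\ldots,l_d$. By (B) and the description of the Chow groups of $Q$
\cite[section 68]{EKM}, the module $E(Q)$ has the basis
$$1,h,\ldots,h^d,\ l_0,\ldots,l_d.$$
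We have $hl_i=l_{i-1}$, where $l_i=0$ for $i<0$. Since $\Laz$ lies in
degrees $\leq 0$, a class of codimension $c$ is a linear combination of
basis elements of codimension at least $c$.

The special orthogonal group is generated by additive subgroups, and so
it acts trivially on $E(Q)$ by homotopy invariance. Therefore the $l_i$
do not depend on the flag, except for the choice of a family of
$d$-planes when $D=2d$. It follows that, for an even-dimensional
quadric $Y$ over a field $F$ with signed discriminant $\delta$, the
absolute Galois group of $F(\sqrt{\delta})$ acts trivially on
$E(\ov{Y})$.

The first two lemmas show that $2s(J)$ is a critical dimension for
quadrics, when one works modulo $J$. Related calculations for split
and generic quadrics can be found in \cite{GLPS}.

\begin{lemma}
\label{test}
Let $s=s(J)$, and suppose that $D>2s$. Then there is a polynomial
$z$ over $\Lambda$, depending only on $D$ and $J$, such that $z(h)$
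annihilates all classes of codimension greater than $s$ in $E(Q)$, and
the elements $c_i=\int_Q z(h)h^i$ satisfy $c_0=1$ and $c_i\in J$ for
$1\leq i\leq s$.
\end{lemma}

{\bf Proof. }Let $p_i=\int_{\P^i}1$ and $p(x)=\sum p_ix^i$. This
series is invertible, as $p_0=1$. Write $a(x)p(x)=\sum b_rx^r$, with
$b_r=0$ for $r<0$. For $r\leq D$, the projection formula gives
$$\int_Q h^{D-r}=\int_{\P^{D+1}}h^{D+1-r}a(h)=b_r.$$
By definition of $s$, some multiple $g(x)=\sum g_ix^i$ of $a(x)$ is
congruent to $x^s$ modulo $J$. Then $g_s$ is a unit, and after dividing
by it we can assume that $g_s=1$. Write $g(x)=\mu(x)a(x)p(x)$ with
$\mu(x)=\sum\mu_ix^i$, and let
$$z(h)=\sum_{j=0}^s\mu_{s-j}h^{D-j}.$$
Each power of $h$ here has codimension at least $D-s$, which gives the
first property. Also $c_i=\sum_j\mu_{s-j}b_{j-i}=g_{s-i}$, which gives
the second. \qed

\begin{lemma}
\label{point}
Let $s=s(J)$, and suppose that $D=2s$. Then the class $l_0$ of a point
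does not belong to $\Lambda[h]+J\cdot E(Q)$.
\end{lemma}

{\bf Proof. }For reasons of codimension, $h^{s+1}$ is a linear
combination of $l_0,\ldots,l_{s-1}$. The pushforward to $\P^{2s+1}$
takes $l_i$ to $h^{2s+1-i}$ and takes $h^{s+1}$ to $h^{s+2}a(h)$. This
determines the coefficients. Multiplying by $h^j$, we find that
$$h^{s+1+j}=\sum_{i\geq 0}a_il_{s-1-i-j}\qquad (j\geq 0).$$
Define a $\Lambda$-linear map
$\lambda:E(Q)\arrow(\Lambda/J)[[x]]/(a(x))$ by sending
$1,h,\ldots,h^s$ and $l_s$ to zero, and $l_i$ to $x^{s-1-i}$ for
$0\leq i<s$. Since $x^s=0$ in the target, the formula above gives
$\lambda(h^{s+1+j})=x^ja(x)=0$. So $\lambda$ vanishes on
$\Lambda[h]+J\cdot E(Q)$. But $\lambda(l_0)=x^{s-1}$ is not zero. \qed

We also need some quadrics with as few rational classes as possible.

\begin{lemma}
\label{generic}
Let $W$ be a linear space of quadratic forms on a vector space $V$ over
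a field $k$, with no common zero in $\P(V)$ over $\ov{k}$. Let $Y$ be
the quadric over $k(W)$ defined by the generic member of $W$. Then
$R_{k(W)}(Y)=\Lambda[h]$.
\end{lemma}

{\bf Proof. }The universal quadric $Z\subset W\times\P(V)$ is a vector
bundle over $\P(V)$. So $Z$ is smooth, and $E(Z)$ is generated as a
$\Lambda$-algebra by $h$. Since $Y$ is the generic fiber of
$Z\arrow W$, the result follows from (A). \qed

\section{Function fields of Weil restrictions}

Let $A$ be an \'etale algebra over a field $F$, and let
$\Sigma=\Hom_F(A,\ov{F})$. Let $Q$ be the quadric of a quadratic form
of dimension $D+2$ over $A$, where $D>0$. The Weil restriction
$X=R_{A/F}Q$ is a smooth projective geometrically integral variety over
$F$, with
$$\ov{X}=\prod_{\sigma\in\Sigma}Q_\sigma.$$
For an extension $F'$ of $F$, we have $X(F')=Q(A\otimes_FF')$. In
particular, $Q$ has a point over $A\otimes_FF(X)$.

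\begin{theorem}
\label{weil}
Let $J$ be a proper ideal of $\Lambda$, and let $X=R_{A/F}Q$ be as
above, with $D>2s(J)$. Let $Y$ be a smooth quadric over $F$, and let
$\Gamma$ be a subgroup of $\Gal(\ov{F}/F)$ which acts trivially on
$E(\ov{Y})$. Suppose that every orbit of $\Gamma$ on $\Sigma$ has
cardinality divisible by $n$. Then
$$R_{F(X)}(Y)\subset R_F(Y)+J_n\cdot E(\ov{Y}).$$
\end{theorem}

One can always take $n=1$ and $\Gamma=1$, in which case the ideal is
$J$.

\vspace{.1in}

{\bf Proof. }Let $s=s(J)$, and let $y\in R_{F(X)}(Y)$. By (A), $y$
comes from a class $\alpha\in E(X\times Y)$. Let $\ov{\alpha}$ be its
image in $E(\ov{X})\otimes E(\ov{Y})$.

Let $h_\sigma\in E(\ov{X})$ be the hyperplane class of the factor
$Q_\sigma$. Let $N\subset E(\ov{X})$ be the submodule spanned by the
external products of classes on the $Q_\sigma$ in which at least one
factor has codimension greater than $s$. The Galois group permutes the
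factors and preserves codimension. So it preserves $N$, and it permutes
the $h_\sigma$ according to its action on $\Sigma$. Since $D>2s$, the
only basis elements of codimension at most $s$ in $E(Q_\sigma)$ are
$1,h_\sigma,\ldots,h_\sigma^s$. Therefore $E(\ov{X})/N$ is free on the
monomials $h^{\bf i}=\prod_\sigma h_\sigma^{i_\sigma}$, for
${\bf i}\in\{0,\ldots,s\}^\Sigma$, and there are unique elements
$y_{\bf i}\in E(\ov{Y})$ with
$$\ov{\alpha}\equiv\sum_{\bf i}h^{\bf i}\otimes y_{\bf i}
\pmod{N\otimes E(\ov{Y})}.$$
Classes of positive codimension vanish at the generic point of
$\ov{X}$, and so $y_{\bf 0}=y$. Moreover $\Gamma$ fixes $\ov{\alpha}$
and acts trivially on $E(\ov{Y})$. By uniqueness, $y_{\bf i}$ depends
only on the $\Gamma$-orbit of ${\bf i}$.

We now produce an $F$-rational class close to $y$. Pull back $O(1)$ by
the universal morphism $X_A\arrow Q$, and push it forward by the finite
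\'etale morphism $X_A\arrow X$. This gives a vector bundle $V$ on $X$
which becomes $\bigoplus_\sigma O(1)_\sigma$ over $\ov{F}$. Let $z$ be
the polynomial of Lemma \ref{test}. The product
$\prod_\sigma z(h_\sigma)$ is a symmetric polynomial in the $h_\sigma$,
and hence a polynomial over $\Lambda$ in the Chern classes of $V$. So
it comes from a class $\zeta\in E(X)$. Let $\xi\in R_F(Y)$ be the image
of the pushforward of $\zeta\cdot\alpha$ to $Y$. Since
$\prod_\sigma z(h_\sigma)$ annihilates $N$, we have
$$\xi=\sum_{\bf i}c_{\bf i}\,y_{\bf i},\qquad\text{where }
c_{\bf i}=\prod_\sigma c_{i_\sigma}.$$
The term with ${\bf i}={\bf 0}$ is $y$.

Consider any other orbit $O$ of $\Gamma$ on the multi-indices. Both
$c_{\bf i}$ and $y_{\bf i}$ are constant on $O$, and so $O$ contributes
$|O|\,c_{\bf i}\,y_{\bf i}$ to the sum. Let $t\geq 1$ be the number of
nonzero entries of ${\bf i}$. Then $c_{\bf i}\in J^t$. The set of pairs
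$({\bf i},\sigma)$ with ${\bf i}\in O$ and $i_\sigma\neq 0$ has $t|O|$
elements, and it maps $\Gamma$-equivariantly to $\Sigma$. So each of
its orbits has cardinality divisible by $n$. It follows that $n$
divides $t|O|$, or equivalently that $n/\gcd(n,t)$ divides $|O|$. Thus
$|O|\,c_{\bf i}\in J_n$. We conclude that
$y-\xi\in J_n\cdot E(\ov{Y})$. \qed

\section{Extensions in which the $u$-invariant falls}

Here is the general existence theorem. After stating it, we obtain the
results described in the introduction by choosing the formal group law.

\begin{theorem}
\label{main}
Let $K_0/F_0$ be a field extension of finite degree $n$, in
characteristic zero. Let $I$ and $J$ be proper ideals of $\Lambda$ with
$J_n\subset I\subset J$ and $s(I)<\infty$. Put
$$m=2s(J)+2,\qquad M=2s(I)+2.$$
Then there is a regular extension $F$ of $F_0$ such that, with
$K=K_0\otimes_{F_0}F$:

(1) $u(F)=M$ and $u(K)=m$;

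(2) $u(L)\leq m$ for every finite extension $L$ of $K$;

(3) if $n$ divides $M$, then some trace form from $K$ of dimension $M$
is anisotropic over $F$.

The field $F$ can be taken to be nonreal. For $K_0/F_0=\C/\R$, it can
also be taken to be real.
\end{theorem}

\begin{corollary}
\label{quadratic}
For every $r\geq 2$, there is a quadratic extension $K/F$ with
$u(K)=2^r$ and $u(F)=2^{r+1}-2$, such that $F$ has an anisotropic trace
form from $K$ of dimension $2^{r+1}-2$. One can arrange either that $F$
contains $\C$, or that $F$ is real and $K=F(\sqrt{-1})$.
\end{corollary}

\begin{corollary}
\label{linear}
Let $K_0/F_0$ be a finite extension in characteristic zero whose degree
is divisible by $2^k$. Let $m$ and $M$ be multiples of 4 with
$$8\leq m\leq M\leq 2^k(m-4)+4.$$
Then there is a nonreal regular extension $F$ of $F_0$ with $u(F)=M$
and $u(K_0\otimes_{F_0}F)=m$.
\end{corollary}

{\bf Proof }(Corollary \ref{quadratic}).
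Let $\Lambda$ be the ring of integers in the unramified extension of
$\Q_2$ of degree $r-1$, and let $e=2^{r-1}-1$. By Lubin and Tate, there
is a formal group law over $\Lambda$ with $[2](x)=2x+x^{e+1}$
\cite[Theorem 1]{LT}. Then $a(x)=2+x^e$ is an Eisenstein polynomial. So
$\Lambda[[x]]/(a(x))$ is a discrete valuation ring with uniformizer
$x$, in which 2 has valuation $e$. Hence $s(2^j\Lambda)=je$.

Take $J=(2)$ and $I=(4)$. Then $J_2=2J+J^2=I$, and we get
$m=2e+2=2^r$ and $M=4e+2=2^{r+1}-2$. Apply Theorem \ref{main} to
$\C(\sqrt{t})/\C(t)$ or to $\C/\R$. \qed

{\bf Proof }(Corollary \ref{linear}).
Let $\Lambda=\F_2[[w]]$, with the formal group law of the elliptic
curve $Y^2+wXY+Y=X^3$. Its multiplication by 2 is a power series in
$x^2$, and it begins $wx^2+x^4+\cdots$
\cite[section IV.1 and Corollary IV.4.4]{Silverman}. By the Weierstrass
preparation theorem, $a(x)$ is a unit times $x(x^2+v)$, where $v$ is a
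uniformizer of $\Lambda$.

We claim that $s(v^b\Lambda)=2b+1$ for $b\geq 1$. Let
$B=(\Lambda/v^b)[[x]]$. Modulo $x(x^2+v)$ we have $x^{2b+1}=v^bx=0$. On
the other hand, $x$ is not a zero divisor in $B$. So if $x^{2b}$ were a
multiple of $x(x^2+v)$, then $x^{2b-1}$ would vanish in
$B/(x^2+v)=\F_2[x]/(x^{2b})$, which is false. This proves the claim.

Write $m=4b+4$ and $M=4c+4$, so that $1\leq b\leq c\leq 2^kb$. Take
$J=(v^b)$ and $I=(v^c)$, and let $n=[K_0:F_0]$. Since $2=0$ in
$\Lambda$, the only terms which contribute to $J_n$ are those with
$n/\gcd(n,t)$ odd, and then $2^k$ divides $t$. Therefore
$J_n\subset J^{2^k}\subset I\subset J$, and Theorem \ref{main} applies.
\qed

{\bf Proof }(Theorem \ref{main}).
We begin by choosing the two forms which are to stay anisotropic. If
$n$ divides $M$, let $W$ be the $F_0$-vector space of all
$\Tr\circ\psi$, for $\psi$ a possibly degenerate quadratic form on
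$K_0^{M/n}$. Otherwise, let $W$ be the space of all quadratic forms on
$F_0^M$. Over $\ov{F_0}$, the space $W$ consists of all block diagonal
symmetric matrices, with $n$ blocks in the first case and one in the
second. So the members of $W$ have no common zero, and the determinant
is a nonconstant squarefree polynomial on $W$. Let $W'$ be the space of
all quadratic forms on $F_0^m$. Let $F_1=F_0(W\times W')$, and let $q$
and $q'$ be the generic members of $W$ and $W'$, viewed over $F_1$.
Their quadrics $Y$ and $Y'$ have dimensions $2s(I)$ and $2s(J)$.

Let $F$ be any regular extension of $F_1$, and put
$K=K_0\otimes_{F_0}F$, a field of degree $n$ over $F$. Let $\delta$ be
the signed discriminant of $q$. Since $\delta$ is not a square in
$\ov{F_0}(W\times W')$, the field $F_1(\sqrt{\delta})$ is regular over
$F_0$, and hence so is $F(\sqrt{\delta})$. Thus
$K\otimes_FF(\sqrt{\delta})$ is a field. It follows that the group
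$\Gamma=\Gal(\ov{F}/F(\sqrt{\delta}))$, which acts trivially on
$E(\ov{Y})$, acts transitively on the $n$ embeddings of $K$ in $\ov{F}$.

Call $F$ {\it good }if
$$R_F(Y)\subset\Lambda[h]+I\cdot E(\ov{Y})
\quad\text{and}\quad
R_K(Y')\subset\Lambda[h]+J\cdot E(\ov{Y'}).$$
The field $F_1$ is good, by Lemma \ref{generic} applied over $F_0(W')$
and over $K_0(W)$. The union of a chain of good fields is good, by (A).
If $F$ is good, then Lemma \ref{point} shows that $q$ is anisotropic
over $F$ and $q'$ is anisotropic over $K$.

We claim that if $F$ is good, then so is $F(X)$ in each of the following
cases.

(i) $X$ is the quadric of a form of dimension greater than $M$ over
$F$.

(ii) $X=R_{L/F}Q$, where $L$ is a finite extension of $K$ and $Q$ is
the quadric of a form of dimension greater than $m$ over $L$.

In both cases $F(X)$ is regular over $F$. In case (i), we have
$\dim X>2s(I)\geq 2s(J)$. So we can apply Theorem \ref{weil} with
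$n=1$, first to $Y$ and $I$ over $F$, and then to $Y'$ and $J$ over
$K$. In case (ii), we have $\dim Q>2s(J)$. Every orbit of $\Gamma$ on
the embeddings of $L$ maps onto the set of embeddings of $K$, and so
its cardinality is divisible by $n$. Since $J_n\subset I$, Theorem
\ref{weil} gives the condition on $Y$. The variety $X_K$ is the Weil
restriction to $K$ of a quadric of the same dimension as $Q$ over the
\'etale algebra $L\otimes_FK$. So Theorem \ref{weil} over $K$, with
$n=1$, gives the condition on $Y'$. This proves the claim.

Now define good fields $F_1\subset F_2\subset\cdots$ as follows. Given
$F_j$, well-order the set of varieties of types (i) and (ii) over
$F_j$. Adjoin their function fields one after another, taking unions at
limit ordinals, and let $F_{j+1}$ be the result. All the extensions
involved are regular, and so each variety is still of type (i) or (ii)
when its turn comes. Let $F$ be the union of the $F_j$. Then $F$ is
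good. Any form over $F$, and any finite extension of $K$ together with
a form over it, is defined at some finite stage. So every form of
dimension greater than $M$ over $F$ is isotropic, as is every form of
dimension greater than $m$ over a finite extension of $K$. In
particular $F$ is nonreal. Since $q_F$ and $q'_K$ are anisotropic,
statements (1), (2), and (3) follow.

It remains to produce a real field when $K_0/F_0=\C/\R$. Choose an
ordering of $F_1$, and repeat the construction with ordered fields,
using in (i) only the forms which are indefinite for the given
ordering. An ordering of $F$ extends to the function field of a smooth
variety $X$ if $X$ has a point over the real closure $F^r$. That is
clear for an indefinite quadric. It holds in case (ii) because
$L\otimes_FF^r$ is a product of algebraically closed fields. We obtain
a good ordered field $F$ over which every indefinite form of dimension
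greater than $M$ is isotropic, so that $u(F)\leq M$. The statements
about $K$ hold as before. Finally, $n=2$ divides $M$, and so $q$ is a
trace form from $F(\sqrt{-1})$. Such a form is hyperbolic over every
real closure of $F$. Since $q_F$ is anisotropic, $u(F)=M$. \qed

\section{Upper bounds}

By Springer's theorem, the $u$-invariant of a nonreal field cannot fall
in an extension of odd degree. This explains why only the 2-part of the
degree appears in Corollary \ref{linear}. For trace forms, there is a
simple upper bound in any degree.

\begin{lemma}
\label{trace}
Let $K/F$ be an extension of degree $n\geq 2$, with $K$ nonreal and
$u(K)=m$. Then every anisotropic trace form from $K$ has dimension at
most $n(m-1)$.
\end{lemma}

{\bf Proof. }Let $c\in K$ be a nonzero element of trace zero, and let
$\psi$ be a form of dimension at least $m$ over $K$. Then
$\psi\perp\langle -c\rangle$ is isotropic, and so $\psi$ represents
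$c$. Therefore $\Tr\circ\psi$ is isotropic. \qed

Corollary \ref{quadratic} shows that this bound is attained when $n=2$
and $m\geq 4$ is a power of two. For any power of two $n\geq 2$ and any
multiple $m\geq 8$ of 4, we can take $M=n(m-4)$ in the proof of
Corollary \ref{linear}. Part (3) of Theorem \ref{main} then gives an
anisotropic trace form of dimension $n(m-4)$. So the bound is
asymptotically sharp as $m\arrow\infty$, in every 2-power degree.

For arbitrary forms a gap remains. Suppose that $\sqrt{-1}\in F$ and
$K=F(\sqrt{a})$, and let us recall the argument of Elman and Lam in
this case. An anisotropic form over $F$ can be written as
$\varphi\perp(\langle 1,-a\rangle\otimes\rho)$ with $\varphi_K$
anisotropic \cite[section VII.3]{Lam}. The second summand is isomorphic
to $\langle 1,a\rangle\otimes\rho$, which is the trace form of
$\frac{1}{2}\rho_K$. So Lemma \ref{trace} gives $u(F)\leq 3u(K)-2$,
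whereas our examples have $u(F)=2u(K)-2$. We do not know whether
$u(F)\leq 2u(K)$ for every quadratic extension of a nonreal field.

Finally, Pfister conjectured that the function field of a real variety
of dimension $r$ has $u$-invariant at most $2^r$
\cite[Chapter 8]{Pfister}, and Benoist proved this for $r=2$ using
Hodge theory \cite{Benoist}. For such a field $F$, the Tsen-Lang
theorem says that every finite extension of $F(\sqrt{-1})$ has
$u$-invariant at most $2^r$. The real fields of Corollary
\ref{quadratic} have the same property, by part (2) of Theorem
\ref{main}. So for every $r\geq 2$, that property alone cannot give any
bound better than $2^{r+1}-2$.

\begin{thebibliography}{99}

\bibitem{Benoist} O.~Benoist. The period-index problem for real
surfaces. {\it Publ.\ Math.\ IHES }{\bf 130} (2019), 63--110.

\bibitem{EKM} R.~Elman, N.~Karpenko, and A.~Merkurjev. {\it The
algebraic and geometric theory of quadratic forms. }American
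Mathematical Society (2008).

\bibitem{EL} R.~Elman and T.~Y.~Lam. Quadratic forms under algebraic
extensions. {\it Math.\ Ann.\ }{\bf 219} (1976), 21--42.

\bibitem{GLPS} N.~Geldhauser, A.~Lavrenov, V.~Petrov, and P.~Sechin.
Morava K-theory of orthogonal groups and motives of projective
quadrics. arXiv:2011.14720.

\bibitem{Izhboldin} O.~Izhboldin. Fields of $u$-invariant 9. {\it Ann.\
Math.\ }{\bf 154} (2001), 529--587.

\bibitem{Karpenko} N.~Karpenko. Fields of any $u$-invariant but a
2-power minus 1 or 3. Preprint.

\bibitem{Lam} T.~Y.~Lam. {\it Introduction to quadratic forms over
fields. }American Mathematical Society (2005).

\bibitem{LS} A.~Lavrenov and P.~Sechin. Invertible Morava motives in
quadrics. arXiv:2504.20029.

\bibitem{LM} M.~Levine and F.~Morel. {\it Algebraic cobordism.
}Springer (2007).

\bibitem{LT} J.~Lubin and J.~Tate. Formal complex multiplication in
local fields. {\it Ann.\ Math.\ }{\bf 81} (1965), 380--387.

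\bibitem{Merkurjev} A.~Merkurjev. Simple algebras and quadratic forms.
{\it Math.\ USSR Izv.\ }{\bf 38} (1992), 215--221.

\bibitem{NZ} A.~Nenashev and K.~Zainoulline. Oriented cohomology and
motivic decompositions of relative cellular spaces. {\it J.\ Pure
Appl.\ Algebra }{\bf 205} (2006), 323--340.

\bibitem{Pfister} A.~Pfister. {\it Quadratic forms with applications to
algebraic geometry and topology. }Cambridge University Press (1995).

\bibitem{Silverman} J.~Silverman. {\it The arithmetic of elliptic
curves. }Springer (1986).

\bibitem{Vishikgeneric} A.~Vishik. Generic points of quadrics and Chow
groups. {\it Manuscripta Math.\ }{\bf 122} (2007), 365--374.

\bibitem{Vishiku} A.~Vishik. Fields of $u$-invariant $2^r+1$. {\it
Algebra, arithmetic, and geometry: in honor of Yu.~I.~Manin, }v.~2,
661--685. Birkh\"auser (2009).

\bibitem{VY} A.~Vishik and N.~Yagita. Algebraic cobordisms of a Pfister
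quadric. {\it J.\ London Math.\ Soc.\ }{\bf 76} (2007), 586--604.

\end{thebibliography}

\end{document}
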